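# Invariant tori near every state of a Bose-Einstein condensate in an infinite tilted lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** The phase space of a condensate in a tilted optical lattice is expected to have a Kolmogorov-Arnold-Moser structure when the coupling $\varepsilon$ between wells is small. The classical theorem does not establish this: there are infinitely many wells, the ladder is completely resonant, and the nonlinear frequency shifts vanish in the tails of the wave packet. We prove that the single-band model has full-dimensional invariant tori below a threshold in $\varepsilon$ that does not depend on the tilt, the interaction strength or the size of the packet. They follow any prescribed population profile with bounded neighbor ratios, including exponential ones. Every normalized state lies within a power of $\varepsilon$ of such a torus.

---

Cold atoms in tilted optical lattices offer a clean setting in which to study the competition between localization and nonlinearity. Without interactions, the Wannier-Stark (WS) states form a ladder of equally spaced levels and a wave packet performs Bloch oscillations, as observed with both atoms and condensates [1]. Interactions couple these states. Thommen, Garreau and Zehnlé [2] wrote the resulting dynamics as an integrable Hamiltonian plus a perturbation of size $\varepsilon$, and computed a Poincaré section for three populated wells. They concluded that the phase space has a Kolmogorov-Arnold-Moser (KAM) structure, governed by $\varepsilon$ alone. Later simulations found both regular motion and subdiffusive spreading [3].

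Rigorous results are more limited. Stationary states of the clean lattice were constructed in Ref. [4]. The closest result we know is that of Hu and Sun [5], who add a random potential to the tilt and use it as a parameter. They obtain solutions with finitely many frequencies and power-law bounds on the tails, under a smallness condition that depends on the excited sites. They leave open both the use of the amplitudes as parameters and the existence of almost periodic states.

Full-dimensional tori are known in other infinite systems [6–9]. Those theorems rely on external parameters, on rapidly decaying amplitudes, or on couplings that become weaker or smoother at distant sites. For nonlinear Schrödinger equations without external parameters, infinite-dimensional tori have been obtained as limits of finite-dimensional ones [10]. In this paper we construct full-dimensional tori in the clean tilted lattice, with a prescribed population in every well.

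We consider the amplitudes $c_n$ of the WS states of one band. They obey $i\dot c_n=\partial H/\partial c_n^*$, with

$$H=\sum_{n\in\mathbb Z}\Big(Fn|c_n|^2+\frac G2|c_n|^4\Big)+\frac G2{\sum}'\chi_{n_1n_2n_3n_4}c_{n_1}^*c_{n_2}^*c_{n_3}c_{n_4}.\tag{1}$$

The prime excludes four equal indices. The coefficients are real and symmetric, and

$$|\chi_{n_1n_2n_3n_4}|\le\varepsilon^{d},\qquad d=\max_in_i-\min_in_i .\tag{2}$$

The model of Ref. [2] is the case where only $\chi_{n,n,n,n\pm1}$ and their permutations are kept.

The tight-binding equation

$$i\dot\psi_x=Fx\psi_x-J(\psi_{x+1}+\psi_{x-1})+g|\psi_x|^2\psi_x\tag{3}$$

is also covered, with no truncation. Its WS states are the Bessel functions $\varphi_n(x)=\mathcal J_{x-n}(2J/F)$, which satisfy $|\varphi_n(x)|\le|J/F|^{|x-n|}/|x-n|!$. For small $J/F$, expansion in this orthonormal basis gives Eqs. (1) and (2) with $G=g\sum_x\varphi_0(x)^4$ and $\varepsilon=11|J/F|$.

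Write $c_n=\sqrt{I_n}\,e^{-i\theta_n}$. For $\varepsilon=0$ the populations $I_n$ are constant and the frequencies are $Fn+GI_n$. A combination with integer coefficients $k_n$ satisfying $\sum k_n=\sum nk_n=0$ does not feel the tilt. In the tails its frequency is of order $GI_n$ or less, and the coupling is of order $\varepsilon GI_n$. The problem therefore gets no easier far from the center, and it involves infinitely many time scales. Our result is the following.

**Theorem.** *There are absolute constants $M_0$ and $C_0$ with the following property. Let $M\ge M_0$, $\varepsilon\le M^{-C_0}$, $F\in\mathbb R$ and $G\ne0$. Let $(a_n)$ be any summable positive sequence with*

$$M^{-1}\le a_{n+1}/a_n\le M.\tag{4}$$

*Then there are frequencies $\omega_n$ and continuous real functions $\mathcal I_n,U_n$ on $\mathbb T^{\mathbb Z}$ such that:*

*(a) for every $\vartheta\in\mathbb T^{\mathbb Z}$, the following is a solution of the equations of motion:*

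$$I_n(t)=\mathcal I_n(\vartheta+\omega t),\qquad\theta_n(t)=\vartheta_n+\omega_nt+U_n(\vartheta+\omega t);\tag{5}$$

*(b) $|\mathcal I_n/a_n-1|\le4/M$ and $|U_n|\le1/M$ for all $n$, and $\vartheta\mapsto\vartheta+U(\vartheta)$ is a bijection of $\mathbb T^{\mathbb Z}$;*

*(c) $k\cdot\omega\neq0$ for every nonzero integer vector $k$ of finite support.*

*The same holds for any finite chain of wells.*

The torus is thus a graph over all the phases. Each orbit is almost periodic in $\ell^2$ and dense in the torus.

The theorem implies that such tori are found near every state. Given $c\in\ell^2$ with $\|c\|=1$, take $a_n=\sup_p|c_p|^2M^{-|n-p|}$. This profile satisfies Eq. (4), $a_n\ge|c_n|^2$, and $\sum_n(a_n-|c_n|^2)\le2/(M-1)$. Let $\tilde c$ be the point of its torus that has the same phases as $c$. With $M=\varepsilon^{-1/C_0}$,

$$\|\tilde c-c\|^2\le\sum_n\big||\tilde c_n|^2-|c_n|^2\big|\le7\varepsilon^{1/C_0}.\tag{6}$$

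The proof rests on two ideas. First, we lower a frequency resolution by a factor $M$ at each step, and a well takes part only once this resolution has reached its own nonlinear shift. Fast oscillations are then removed before slow ones. Second, we impose no Diophantine condition. We sum coefficients to the power $s=1/8$ and choose the frequencies one digit at a time. In this norm a resonant term grows by at most $M^{3/8}$ per step, while a weight that measures its resonance falls on average by $M^{-1/2}$.

We borrow the labeling of terms by their spatial extent from Pöschel [7], geometric convergence from Rüssmann's scheme [11], and the a posteriori adjustment of frequencies from Moser [12]. Fractional moments come from localization theory [13], and the digits are chosen by the method of conditional expectations [14].

We rescale time so that $G=1$ and first keep only the wells $|n|\le N$. Below, $C$ denotes absolute constants, $M$ is large compared with them, and $|k|=\sum|k_n|$. Put $I_n=I_n^0+y_n$, where $I^0$ will be determined later. Then

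$$H=\text{const}+\sum_n(Fn+I_n^0)y_n+P,\tag{7}$$

where $P$ consists of $\frac12\sum y_n^2$ and the coupling.

We expand all functions in monomials $m=(A,k,\alpha)$, standing for $e^{ik\cdot\theta}y^\alpha$. The *label* $A$ is an interval of wells containing the supports of $k$ and $\alpha$. The term $y_n^2$ has label $\{n\}$, and a coupling term has the smallest interval containing its four indices. Derivatives keep their label. Products, whose factors will always overlap, take the union of the labels.

Let $\mu_j=M^{-j}$ and define integers $T_n$ by

$$M\mu_{T_n}\le a_n<M^2\mu_{T_n}.$$

By Eq. (4), $|T_{n+1}-T_n|\le1$. The steps are $j\ge j_0=\min T_n$. Well $n$ is *active* at step $j$ if $T_n\le j$, and *dormant* otherwise. With $\ell=\max(j-T_n,0)$, set

$$\begin{gathered}r_n^j=\mu_{T_n}M^{-100-5\ell/3},\qquad\rho_n^j=\mu_{T_n}M^{-4\ell/3},\qquad\Omega_A^j=\max_{n\in A}\,(r_n^j\rho_n^j)^{-1},\\ \kappa_n^j=1+2(2^{-\ell}+\tau_j)\log M .\end{gathered}\tag{8}$$

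Here $\tau_j=1$ if $|F|<\mu_j$, and $\tau_j=0$ otherwise. Also let $\lambda_n^j=2^{-\ell}$ for active wells and $\lambda_n^j=0$ for dormant ones.

The approximate frequencies are $\omega_n^j=Fn+a_n$ for $j\le T_n$, and then

$$\omega_n^{j+1}=\omega_n^j+\xi_n^j,\qquad|\xi_n^j|\le\mu_j\qquad(j\ge T_n).\tag{9}$$

The digits $\xi_n^j$ are to be chosen, and $\omega=\lim_j\omega^j$.

Let $\langle D\rangle_j=|D|$ if $\tau_j=1$, and $\langle D\rangle_j=\operatorname{dist}(D,F\mathbb Z)$ if $\tau_j=0$. The resonance weight is

$$W_j(k)=Y_j(k)^{1/2}+|k|\,Y_j(k)^{-1/2},\qquad Y_j(k)=1+\langle k\cdot\omega^j\rangle_j/\mu_j.\tag{10}$$

We have $W_j(0)=1$ and $W_j(k)\ge\max(1,2|k|^{1/2})$. Since $Y_j$ is even and $Y_j(k+k')\le Y_j(k)Y_j(k')$, we also have

$$Y_j(k+k')^{-1/2}\le Y_j(k)^{-1/2}Y_j(k')^{1/2},$$

and likewise with $k,k'$ exchanged. It follows that $W_j(k+k')\le W_j(k)W_j(k')$.

The weight and the active size of a monomial are

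$$\begin{aligned}w^j(m)&=W_j(k)\,\big[(r^j)^\alpha\,\Omega_A^j\big]^s\exp\sum_{n\in A}\kappa_n^j(1+|k_n|),\\ L_j(m)&=\sum_{n\in A}\lambda_n^j(1+|k_n|+\alpha_n).\end{aligned}\tag{11}$$

If the labels of $m$ and $m'$ both contain $n$, then

$$w^j(mm')\le(\Omega^j_{\{n\}})^{-s}w^j(m)w^j(m'),\qquad L_j(mm')\le L_j(m)+L_j(m').\tag{12}$$

We locate a well by $q_j(n)=\sum_{p\le n}\lambda_p^j$, and a monomial by $q_j(m)=q_j(\max A)$. For nonnegative numbers $f_m$, define

$$\|f\|_j=\sup_{x\in\mathbb R}\ \sum_{m:\ q_j(m)\in[x,x+1]}f_m .$$

Write $\lambda(A)=\sum_{n\in A}\lambda_n^j$, which is at most $|A|$ and at most $L_j(m)$. Summing over unit windows, and using $\lambda^{j+1}\ge\lambda^j/2$, gives

$$\sum_me^{-|q_j(m)-x|}f_m\le4\|f\|_j,\qquad\sum_{m:\,n\in A}f_m\le4\|e^{\lambda(A)}f\|_j,\qquad\|f\|_{j+1}\le2\|f\|_j.\tag{13}$$

The perturbation is fed into the iteration gradually. Let $P^j$ be the part of $P$ whose labels satisfy $\min_{n\in A}T_n=j$. For *every* monomial with such a label, whether or not it occurs in $P$, define $\bar P^j_m>0$ by

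$$(\bar P_m^j)^s\,w^j(m)=M^{-4}e^{-3(|A|+|k|+|\alpha|)}.\tag{14}$$

This number depends neither on the digits nor on $N$.

If $n$ is the last well of $A$ with $T_n=j$, then $q_j(m)=q_j(n)$ and $\lambda_n^j=1$. A window contains at most two such wells. The sum of $e^{-3(|A|+|k|+|\alpha|)}$ over monomials whose label contains a given well is less than one. Hence

$$\|(\bar P^j)^sw^j\|_j\le2M^{-4}.\tag{15}$$

We check that $|P_m^j|\le\bar P_m^j$ whenever $|I_n^0-a_n|\le3\mu_{T_n}$ for all $n$. On $A$ we have $\ell=0$, $\kappa_n^j\le5\log M$ and $a_n<M^2\mu_j$. For $y_n^2$ this gives $w^j(m)^8\le M^{-60}$, so $\bar P_m^j\ge1$.

A coupling term has $|A|\ge2$, $|k|\le4$ and $\sum k_n=0$. For either value of $\tau_j$ we then have $\langle F\sum nk_n\rangle_j\le4|A|\mu_j$, so $W_j(k)\le M^3|A|$. Also $\Omega_A^j\le M^{100+2|A|}\mu_j^{-2}$. Cauchy's estimate on $|y_n|\le\mu_{T_n}$ gives

$$|P_m^j|\le|A|^4\varepsilon^{|A|-1}(2M^2\mu_j)^2\prod_n\mu_{T_n}^{-\alpha_n}.$$

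Therefore $|P_m^j|/\bar P_m^j\le\varepsilon^{|A|-1}M^{C|A|}(e^{24}M^{-100})^{|\alpha|}$. This is at most one for a suitable $C_0$.

We now describe step $j$. It acts on $\nu^j\cdot y+R^j$, where every label of $R^j$ contains an active well and $R^{j_0}=P^{j_0}$. The running frequencies $\nu^j$ are for now arbitrary real vectors with

$$|\nu_n^j-\omega_n|\le\mu_{\max(j,T_n)+1}.\tag{16}$$

We set $I_n^0=\nu_n^{j_0}-Fn$, so that $|I_n^0-a_n|\le3\mu_{T_n}$. Monomials are sorted into three classes:

- *Eliminated* (the set $\mathcal E$): $A$ is entirely active, $k\ne0$, and $\langle k\cdot\omega^{j+1}\rangle_{j+1}\ge4|k|\mu_{j+1}$.
- *Absorbed*: $A$ is entirely active, $k=0$, and $|\alpha|\le1$.
- *Kept*: all others.

On $\mathcal E$, Eqs. (9) and (16) give $|k\cdot\nu^j|\ge|k|\mu_{j+1}$. We use the real generating function

$$S(\theta,y')=\sum_{m\in\mathcal E}\frac{iR_m^j}{k\cdot\nu^j}\,e^{ik\cdot\theta}y'^\alpha.$$

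It defines the canonical map $\Phi_j:(\theta',y')\mapsto(\theta'+u,y'+v)$, where

$$u=-\partial_yS(\theta'+u,y'),\qquad v=\partial_\theta S(\theta'+u,y').\tag{17}$$

Only active wells move, so every $P^i$ with $i>j$ is unchanged. Since $\nu^j\cdot\partial_\theta S=-R^j_{\mathcal E}$, we obtain, dropping primes,

$$(\nu^j\cdot y+R^j)\circ\Phi_j=\text{const}+(\nu^j+\Delta^j)\cdot y+R^j_{\rm kept}+Q.\tag{18}$$

Here $\Delta^j\cdot y$ collects the absorbed linear terms, and

$$Q=\big[R^j(\theta+u,y+v)-R^j(\theta,y)\big]-\big[R^j_{\mathcal E}(\theta+u,y)-R^j_{\mathcal E}(\theta,y)\big].$$

We put $R^{j+1}=R^j_{\rm kept}+Q+P^{j+1}$.

All these series have coefficientwise majorants that do not depend on $\nu$. Start from $\bar R^{j_0}=\bar P^{j_0}$. Given $\bar R^j$, let $\bar S_m=\bar R_m^j/(|k|\mu_{j+1})$ and $B_k=\exp\sum_p|k_p|\bar u_p$. With $e_n$ the $n$th unit vector, define

$$\begin{aligned}\bar u_n&=\sum_{m\in\mathcal E}\alpha_n\bar S_m\,e^{ik\cdot\theta}y^{\alpha-e_n}B_k,\qquad\bar v_n=\sum_{m\in\mathcal E}|k_n|\bar S_m\,e^{ik\cdot\theta}y^\alpha B_k,\\ \bar Q&=\sum_m\bar R_m^j\,e^{ik\cdot\theta}\big[B_k(y+\bar v)^\alpha-y^\alpha\big],\qquad\bar R^{j+1}=\bar R^j_{\rm kept}+\bar Q+\bar P^{j+1}.\end{aligned}\tag{19}$$

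The equation for $\bar u$ is solved by monotone iteration from zero. Its iterates and their increments majorize those of Eq. (17). The series $\bar Q$ majorizes $Q$ because the second bracket in $Q$ only cancels terms of the first.

We claim that the digits can be chosen so that, for all $j$,

$$\|(\bar R^j)^sw^j\|_j\le\eta=M^{-3}.\tag{20}$$

For $j=j_0$ this follows from Eq. (15). Assume it at step $j$. During the induction we write $L,\lambda,q,\xi$ for $L_j,\lambda^j,q_j,\xi^j$.

Take the $\xi_n$ at first to be independent and uniform on $[-\mu_j,\mu_j]$. The key estimate is that, for every $m$ whose label contains an active well,

$$\mathbb E\big[e^{6L}w^{j+1}(m)\,(\mathbf 1_{\rm kept}+M^{-1})\big]\le CM^{-1/24}w^j(m).\tag{21}$$

To prove it, let $|\alpha|_{\rm a}$ be the degree of $m$ in the active wells. Equation (8) gives

$$\frac{e^{6L}w^{j+1}}{w^j}\le\frac{W_{j+1}}{W_j}\,M^{3/8}\,\big(e^6M^{-5/24}\big)^{|\alpha|_{\rm a}}\,\big(e^6M^{-1}\big)^{\sum_{n\in A}\lambda_n(1+|k_n|)}\,M^{-2(\tau_j-\tau_{j+1})(|A|+|k|)}.\tag{22}$$

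There is at most one step at which $\tau_j\ne\tau_{j+1}$. At that step $Y_{j+1}\le1+M$, so $W_{j+1}\le2M^{1/2}(1+|k|)W_j$. The last factor in Eq. (22) then gives Eq. (21).

At any other step $\langle\cdot\rangle_j=\langle\cdot\rangle_{j+1}$, and we drop the index. Suppose that $k_n\ne0$ for some active $n$. Let $D=k\cdot\omega^j$ and $\Xi=\sum k_n\xi_n$, the sum running over active wells. Then

$$\mathbb E\langle D+\Xi\rangle^{-1/2}\le C(\mu_j+\langle D\rangle)^{-1/2}.\tag{23}$$

Indeed, the mean of $\langle\cdot\rangle^{-1/2}$ over any interval of length $2t$ is at most $C\min(t,|F|)^{-1/2}$, where $|F|$ is read as infinite if $\tau_j=1$. Averaging over one digit alone thus gives the bound $C\mu_j^{-1/2}$.

For the other half of Eq. (23), recall that a sum of independent symmetric unimodal variables is symmetric unimodal, and hence a mixture of uniform laws on intervals $[-t,t]$ [15]. Each such law gives at most $C\langle D\rangle^{-1/2}$. This is immediate for $t\le\langle D\rangle/2$, and otherwise follows from the bound on the mean, since $\langle D\rangle\le|F|$.

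Equation (23) yields $\mathbb EY_{j+1}^{-1/2}\le CM^{-1/2}Y_j^{-1/2}$. If instead $k$ vanishes on the active wells, then $Y_{j+1}\ge Y_j$. In both cases $Y_{j+1}\le M(Y_j+|k|)$, and therefore

$$\mathbb EW_{j+1}\le CM^{1/2}W_j .$$

The term $M^{-1}$ in Eq. (21) thus contributes at most $CM^{-1/8}w^j$. There remain three kinds of kept monomials.

(i) The label contains both active and dormant wells. Since $T_n$ varies by at most one between neighbors, the label contains a well with $T_n=j$, that is, with $\lambda_n=1$. The mean of Eq. (22) is at most $CM^{1/2+3/8-1}=CM^{-1/8}$.

(ii) The label is entirely active and $k\neq0$. If $m$ is kept, then $Y_{j+1}\le5|k|$, so $W_{j+1}\le6|k|Y_{j+1}^{-1/2}$. Hence $\mathbb E[W_{j+1}\mathbf 1_{\rm kept}]\le CM^{-1/2}W_j$, and the total factor is again $CM^{-1/8}$.

(iii) The label is entirely active, $k=0$ and $|\alpha|\ge2$. The factor is at most $CM^{3/8-10/24}=CM^{-1/24}$.

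This proves Eq. (21).

We next turn this average into one choice of digits that works in all windows. Let

$$f_m=(\bar R_m^j)^se^{4L}w^{j+1}(m)\,(\mathbf 1_{\rm kept}+M^{-1}),$$

which depends only on the digits in $A$. Fix the digits from left to right, each time so that the conditional expectation of $\sum_me^{q(m)}f_m$ does not increase. This expectation is finite by Eqs. (20) and (21). Once the wells up to $p$ have been treated, terms with $\min A>p$ are unchanged and terms with $\max A\le p$ are determined. So, for every $p$,

$$\sum_{\max A\le p}e^{q(m)}f_m\le\sum_{\min A\le p}e^{q(m)}\,\mathbb Ef_m .$$

Given $x$, take for $p$ the last well with $q(p)\le x+1$. On the right-hand side $q(m)-x\le1+L$, and hence $q(m)-x\le2+2L-|q(m)-x|$. Equation (13) now gives $\|f\|_j\le C\|e^{2L}\mathbb Ef\|_j$. Together with Eqs. (20) and (21), this shows that for the chosen digits

$$\|(\bar R^j_{\rm kept})^sw^{j+1}\|_j\le CM^{-1/24}\eta,\qquad\|(\bar R^j)^se^{4L}w^{j+1}\|_j\le CM^{23/24}\eta.\tag{24}$$

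It remains to estimate $\bar Q$. Call $\sum_mh_m^se^{L}w^{j+1}(m)$ the *size* of a nonnegative series $h$. It is subadditive because $s<1$. If all labels of $h$ contain $n$, let $[h]_n$ be its size divided by $(\Omega_{\{n\}}^{j+1})^s$. By Eq. (12), multiplication by $h$ increases the size of any series whose labels contain $n$ by at most the factor $[h]_n$. We show that, with $\zeta=M^{-2}$,

$$[\bar u_n]_n\le\zeta\lambda_n,\qquad[\bar v_n]_n\le\zeta\lambda_n(r_n^{j+1})^s.\tag{25}$$

Suppose the first bound holds for some iterate of $\bar u$. Multiplication by $e^{\bar u_p}$ then costs at most $1+2\zeta\lambda_p$, so multiplication of $m$ by $B_k$ costs at most $e^{2\zeta L}\le e^L$. Moreover $\alpha_n^s\le e^L/\lambda_n$ for active $n$. For the next iterate, both $[\bar u_n]_n$ and $(r_n^{j+1})^{-s}[\bar v_n]_n$ are therefore at most

$$\Big(\frac{\rho_n^{j+1}}{\mu_{j+1}}\Big)^s\frac1{\lambda_n}\sum_{m:\,n\in A}(\bar R_m^j)^se^{3L}w^{j+1}(m)\le CM^{23/24}\eta\,\lambda_n\le\zeta\lambda_n .$$

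Here we used Eqs. (13) and (24), and $(\rho_n^{j+1}/\mu_{j+1})^s=M^{-(\ell+1)/24}\le\lambda_n^2$. For dormant wells $\bar u_n=\bar v_n=0$. Thus Eq. (25) holds for all iterates and for their limit.

By the same multiplication rule, the part of $\bar Q$ generated by a monomial $m$ has size at most

$$(\bar R_m^j)^se^Lw^{j+1}(m)\,(e^{2\zeta L}-1)\le2\zeta(\bar R_m^j)^se^{2L}w^{j+1}(m).$$

Each monomial $m'$ in this part has a label containing that of $m$, so $|q(m')-q(m)|\le L(m')$. If $q(m')\in[x,x+1]$, then $1\le e^{1+L(m')-|q(m)-x|}$. Summing over $m'$ and then over $m$, with Eqs. (13) and (24), we find

$$\|\bar Q^sw^{j+1}\|_j\le C\zeta M^{23/24}\eta\le C\eta/M.$$

Adding the kept terms and $\bar P^{j+1}$, and using the last inequality of Eq. (13), gives

$$\|(\bar R^{j+1})^sw^{j+1}\|_{j+1}\le CM^{-1/24}\eta\le\eta.$$

This closes the induction, and $\omega$ is now fixed.

We still have to make the running frequencies consistent. An absorbed term proportional to $y_n$ has $w^j(m)\ge e^{\lambda(A)}(\rho_n^j)^{-s}$. Equations (13) and (20) then give

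$$|\Delta_n^j|\le(4\eta)^8\rho_n^j\le\mu_{j+1}/2$$

for active $n$, while $\Delta_n^j=0$ for dormant $n$. Consequently the map

$$(\nu^j)_j\longmapsto\Big(\omega-\sum_{i\ge j}\Delta^i\Big)_j$$

sends the compact convex set defined by Eq. (16) into itself. It is continuous in the product topology, because all series are dominated by majorants independent of $\nu$. The Schauder-Tychonoff theorem provides a fixed point, for which $\nu^{j+1}=\nu^j+\Delta^j$. With $\Psi_j=\Phi_{j_0}\circ\dots\circ\Phi_{j-1}$, Eq. (18) gives

$$H\circ\Psi_j=\text{const}+\nu^j\cdot y+R^j+\sum_{i>j}P^i.\tag{26}$$

We now extract the torus. Recall that $\sum|h_m|\le(\sum|h_m|^s)^{1/s}$. By Eq. (25), both $h=u_n$ and $h=v_n/r_n^{j+1}$ satisfy

$$\sum_m|h_m|\,(r^{j+1})^\alpha e^{|A|+|k|}\le(\zeta\lambda_n^j)^8.\tag{27}$$

Let $\mathcal D_j$ be the set of real $(\theta,y)$ with $|y_n|\le r_n^j/2$. Then $\Phi_j$ maps $\mathcal D_{j+1}$ into $\mathcal D_j$, and all the series above converge absolutely there.

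Take a tangent vector at level $j$ and push it forward by $\Phi_{j-1},\dots,\Phi_{j_0}$. At level $i$, measure it by $z_n^i=\max(|\delta\theta_n|,|\delta y_n|/r_n^i)$, and put $Z_n=\sup_pe^{-|p-n|}z_p^j$. By Eq. (27), the map $\Phi_i$ changes $\delta\theta_n$ and $\delta y_n/r_n^{i+1}$ by at most

$$C(\zeta\lambda_n^i)^8\sup_pe^{-|p-n|}z_p^{i+1}.$$

Since $\sum_i(\lambda_n^i)^8\le2$ and $r_n^i\ge r_n^{i+1}$, downward induction gives $z_n^i\le2Z_n$. The total changes of $\delta\theta_n$ and $\delta y_n/\mu_{T_n}$ are then at most $C\zeta^8Z_n$.

It follows that $\Psi_j(\vartheta,0)=(\vartheta+U,V)$, where $U_n$ and $V_n/\mu_{T_n}$ are bounded by $C\zeta^8$. They are also $C\zeta^8$-Lipschitz for the distance $\sup_pe^{-|p-n|}\operatorname{dist}(\vartheta_p,\vartheta_p')$. These bounds are uniform in $j$ and $N$.

For $j\ge\max T_n$ the last sum in Eq. (26) is empty. By Eqs. (13), (16) and (20), the vector field of $H\circ\Psi_j$ at $y=0$ differs from $(\omega,0)$ by a vector with $z_n^j\le C\mu_j$. The curve $t\mapsto\Psi_j(\vartheta+\omega t,0)$ therefore solves the equations for $\theta_n$ and $y_n/\mu_{T_n}$ up to an error $C\mu_j$.

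Let $N\to\infty$ and $j\to\infty$ with $j\ge\max_{|n|\le N}T_n$. For a finite chain, only $j\to\infty$. By the Arzelà-Ascoli theorem and a diagonal argument, $U_n$, $V_n$, $I_n^0$ and $\omega_n$ converge along a subsequence. The series defining the vector field at each well converges uniformly, by Eqs. (2) and (4). We may thus pass to the limit in the integrated equations, which proves (a) with $\mathcal I_n=I_n^0+V_n$.

Moreover $|\mathcal I_n-a_n|\le4\mu_{T_n}\le4a_n/M$. For each $\theta$, the map $\vartheta\mapsto\theta-U(\vartheta)$ is a contraction in the supremum distance, so it has exactly one fixed point. This proves (b).

For (c), fix $k\neq0$ and a monomial $m=(A,k,0)$. By Eq. (14), it enters the majorant with a positive coefficient independent of $N$, and retains at least this coefficient as long as it is kept. But $w^j(m)\ge(\Omega_A^j)^s\to\infty$. Equation (20) therefore forces $m$ to be eliminated by some step $j(k)$ independent of $N$. Then $|k\cdot\omega|\ge\mu_{j(k)+1}$, and this bound survives the limit. The theorem is proved.

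As an illustration, take a condensate prepared in the three wells $-1,0,1$, as in Ref. [2]. The profile used for Eq. (6) obeys $a_n\le M^{1-|n|}$. Close to this state there is therefore an exact solution that populates every well and remains exponentially localized for all times. The theorem applies equally to arbitrarily broad packets and to power-law tails.

The 1:1 resonance discussed in Ref. [2] shows that an error given by a power of $\varepsilon$ cannot be avoided. Consider the nearest-neighbor Hamiltonian

$$H=\sum_n\Big[\frac n4I_n+\frac12I_n^2+2\varepsilon\sqrt{I_nI_{n+1}}\,(I_{n+1}-I_n)\cos(\theta_{n+1}-\theta_n)\Big].$$

Take $a_0=1/2$ and $a_1=1/4$, with geometric tails of small fixed ratio $b$. Suppose an invariant graph over the phases satisfies $|I_n/a_n-1|\le\delta$, with $\delta$ small. On this graph,

$$\dot\theta_1-\dot\theta_0=O(\delta+\varepsilon),\qquad\dot I_0=2\varepsilon\sqrt{I_0I_1}\,(I_0-I_1)\sin(\theta_1-\theta_0)+O(\varepsilon\sqrt b).$$

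Starting from $\theta_1-\theta_0=\pi/2$, we have $\dot I_0\ge\varepsilon/C$ for a time at least $1/[C(\delta+\varepsilon)]$. Since $I_0$ can vary by at most $\delta$, it follows that $\delta\ge\sqrt\varepsilon/C$. The best exponent for the relative error in (b) thus lies between $1/C_0$ and $1/2$.

In conclusion, the infinite tilted lattice has full-dimensional KAM tori of finite norm near every state, under a condition on $\varepsilon$ alone and without disorder. This proves the regular part of the picture proposed in Ref. [2], for any number of populated wells. The theorem concerns the single-band Hamiltonian (1) and does not address tunneling to higher bands. Its threshold is far below the value $\varepsilon\approx0.08$ used in the simulations of Ref. [2]. It also makes no statement about the measure of the set of tori, and leaves room for chaotic orbits between them. Several questions remain. How long does a packet that starts near one of these tori stay near it? Is $1/2$ the true exponent? Do the tori persist in Eq. (3) when the hopping is comparable to the tilt?

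---

[1] M. Ben Dahan *et al.*, Phys. Rev. Lett. **76**, 4508 (1996); O. Morsch *et al.*, Phys. Rev. Lett. **87**, 140402 (2001).

[2] Q. Thommen, J. C. Garreau and V. Zehnlé, Phys. Rev. Lett. **91**, 210405 (2003).

[3] D. O. Krimer, R. Khomeriki and S. Flach, Phys. Rev. E **80**, 036201 (2009); A. R. Kolovsky, E. A. Gómez and H. J. Korsch, Phys. Rev. A **81**, 025603 (2010).

[4] A. Sacchetti, *Nonlinear Stark-Wannier equation*, arXiv:1703.07245.

[5] S. Hu and Y. Sun, *Localized state for nonlinear disordered Stark model*, arXiv:2603.09243.

[6] J. Fröhlich, T. Spencer and C. E. Wayne, J. Stat. Phys. **42**, 247 (1986).

[7] J. Pöschel, Commun. Math. Phys. **127**, 351 (1990).

[8] J. Bourgain, J. Funct. Anal. **229**, 62 (2005).

[9] D. Dolgopyat, B. Fayad and J. Paradela, arXiv:2605.15928; H. Cong, W. Ding, Z. Zhang and J. Zhao, arXiv:2607.10259; R. Bottini and L. Corsi, arXiv:2612.20670.

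[10] J. Bernier, B. Grébert and T. Robert, *Infinite dimensional invariant tori for nonlinear Schrödinger equations*, preprint (2024); J. Bernier and M. Procesi, arXiv:2610.26044.

[11] J. Pöschel, *KAM à la R*, Regul. Chaotic Dyn. **16**, 17 (2011).

[12] J. Moser, Math. Ann. **169**, 136 (1967).

[13] M. Aizenman and S. Molchanov, Commun. Math. Phys. **157**, 245 (1993).

[14] P. Erdős and J. L. Selfridge, J. Combin. Theory A **14**, 298 (1973).

[15] These are theorems of Wintner and Khinchin; see S. Dharmadhikari and K. Joag-Dev, *Unimodality, Convexity, and Applications* (Academic Press, 1988), Chap. 1.
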